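# A Second Transition in the $k$-Body Embedded Gaussian Unitary Ensemble: From Tracy–Widom to Gaussian Ground-State Fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting distribution of the ground-state energy of the $k$-body embedded unitary ensemble throughout the semicircle regime $2k>m$. The number $m$ of fermions is fixed and the number $l$ of single-particle states tends to infinity. The regime splits at $3k=2m$. Above this point the extreme levels have the universal Airy statistics. Below it the ground-state energy is Gaussian, with an explicit non-universal variance. At the transition we find the Airy process shifted by an independent Gaussian variable. Three fermions with a two-body interaction lie exactly at the transition.

***Introduction.*** Canonical random-matrix theory couples all many-body states with equal strength, whereas physical forces act on a few particles at a time [1]. The embedded ensemble EGUE($k$) of Mon and French [2] removes this defect, and it is natural to ask which predictions of the Gaussian unitary ensemble (GUE) survive. Benet, Rupp and Weidenmüller [3] diagonalized its second moment and located the departure from the semicircle at $2k=m$. From the first correction to a supersymmetric saddle point they concluded that the ensemble behaves like the GUE for $2k>m$. They left the higher corrections uncontrolled and did not examine the ends of the spectrum. Their argument for Poisson statistics in the dilute limit was later questioned [4].

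Much has since been learned about the average spectrum [5]. For $2k>m$, the inequalities of Ref. [6] also exclude outlying levels, but they do not resolve the fluctuations of the extreme ones. These have been studied numerically [7,8]. In the work closest to ours, Carro, Benet and Pérez Castillo [7] observed a smooth passage from a nearly Gaussian law to the Tracy–Widom law [9] as $k/m$ grows. They found an unexplained minimum of the fluctuation exponent near $k/m=0.7$ and posed the analytical treatment as an open problem.

We solve this problem for all fixed $k,m$ with $2k>m$. The condition $2k>m$ does not guarantee GUE fluctuations: at the edge there is a second, sharp transition. Similar transitions are known for deformed and sparse matrices [10,11], whose entries, unlike ours, are independent.

We use three tools. The first is an expansion around the GUE in ribbon graphs, reduced to skeletons as in Ref. [12], which we bound up to an order proportional to $l^k$. The second is the contour formula of Brézin and Hikami [13], applied with a formal source. The third is Ehrhard's inequality [14]. For earlier uses of Gaussian convexity to control fluctuations, see Ref. [15].

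***Definitions.*** For a set $I$ of single-particle states, let $a_I^\dagger$ be the product of the creation operators in ascending order, and $a_I$ its adjoint. The interaction is

$$V_k=\sum_{|I|=|J|=k}v_{IJ}\,a_I^\dagger a_J ,$$

where $v$ is a centered Hermitian Gaussian matrix with $\mathbb E\,v_{IJ}v_{I'J'}=\delta_{IJ'}\delta_{JI'}$. We put $r=m-k$ and

$$N=\binom lm,\quad n=\binom lk,\quad d=\binom lr,\quad M=\binom mk,\quad \chi=\frac{nd}N,\quad \epsilon=\frac dn .$$

As $l\to\infty$ we have $\chi\to M$ and $\epsilon\asymp l^{m-2k}$. With

$$\Lambda^{(s)}(k)=\binom{m-s}k\binom{l-m+k-s}k ,$$

the $m$-particle Hamiltonian $H=V_k/\sqrt{\Lambda^{(0)}(k)}$ satisfies $\mathbb EH^2=1$. Its eigenvalues are $E_1\ge E_2\ge\dots$. Since $H$ and $-H$ have the same law, the ground-state energy is distributed as $-E_1$.

The map $\Omega\psi=M^{-1/2}\sum_{|I|=r}|I\rangle\otimes a_I\psi$ is an isometry into $\mathbb C^d\otimes\mathbb C^n$, and $V_k=M\Omega^\dagger(1\otimes v)\Omega$. Since $\Lambda^{(0)}(k)=NM^2/d$,

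$$H=\sqrt\chi\;\Omega^\dagger(1\otimes W)\,\Omega,\qquad W=v/\sqrt n. \tag{1}$$

Here $W$ is a GUE matrix with limiting spectrum $[-2,2]$. We write $\langle A\rangle=N^{-1}\operatorname{tr}A$. Constants $C,c_0,c_1$ do not depend on $l$. We repeatedly use the standard bound $\mathbb P(\|W\|>C+y)\le e^{-ny^2/2}$.

***Results.*** Define

$$\sigma=\frac{M^{3/2}}{(M-1)\,n},\qquad \delta=\binom kr\frac{M^2}{(M-1)^3}\,\epsilon^2. \tag{2}$$

Let $\mathfrak a_1>\mathfrak a_2>\dots$ be the Airy point process, so that $\mathfrak a_1$ has the GUE Tracy–Widom law. Let $\xi$ be an independent standard Gaussian variable.

**Theorem.** *Fix $k,m$ with $m/2<k<m$, and let $l\to\infty$.*

*(i) If $3k>2m$, then $N^{2/3}(E_a-2)\to\mathfrak a_a$ in distribution, jointly for finitely many $a$.*

*(ii) If $3k=2m$, then in the same sense*

$$N^{2/3}(E_a-2)\to\mathfrak a_a+\delta_c+\sigma_c\,\xi ,$$

*where $\delta_c=\lim N^{2/3}\delta$ and $\sigma_c=\lim N^{2/3}\sigma$ are finite and positive.*

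*(iii) If $3k<2m$, then $\mathbb EE_1-2\sim\delta$, $\operatorname{Var}E_1\sim\sigma^2$, and $(E_1-\mathbb EE_1)/\sigma\to\xi$ in distribution.*

For $k=2$ and $m=3$, part (ii) reads

$$l^2(E_1-2)\to 6^{2/3}\,\mathfrak a_1+9+3\sqrt3\,\xi .$$

***Second moment.*** We use two results of Ref. [3], valid for large $l$. The first is the eigenvector expansion. There are Hermitian matrices $O_\alpha$, independent of $k$, with $\langle O_\alpha O_{\alpha'}\rangle=\delta_{\alpha\alpha'}$. They fall into classes $s=s(\alpha)$ of size $D^{(s)}=\binom ls^2-\binom l{s-1}^2$, and class $0$ consists of the identity. In terms of these,

$$\mathbb E\,H_{\mu\mu'}H_{\nu'\nu}=\frac1N\sum_{\alpha}\lambda_{s(\alpha)}(O_\alpha)_{\mu\nu}(O_\alpha)_{\nu'\mu'},\qquad \lambda_s=\frac{\Lambda^{(s)}(k)}{\Lambda^{(0)}(k)}. \tag{3}$$

Here $\lambda_s=0$ for $s>r$, $0<\lambda_s\le r/m<1/2$ for $1\le s\le r$, and $\lambda_r\to1/M$.

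The second result is duality. Put $R_{IJ}=a_I^\dagger a_J$ and $\kappa_p=\binom lp/\binom mp^2$. Combined with the expansion for rank $m-p$, duality gives

$$B_p:=\kappa_p\sum_{|I|=|J|=p}R_{IJ}\otimes R_{JI}=\sum_{s(\alpha)\le p}\frac{\Lambda^{(s(\alpha))}(m-p)}{\Lambda^{(0)}(m-p)}\,O_\alpha\otimes O_\alpha .$$

These relations are triangular in $(p,s)$. Their coefficients are bounded, and the diagonal ones tend to $1/\binom mp$. Inverting them, we obtain

$$S_j:=\sum_{s(\alpha)\ge1}\lambda_{s(\alpha)}^j\,O_\alpha\otimes O_\alpha=\sum_{p=0}^rb_{jp}B_p,\qquad |b_{jp}|\le C2^{-j},\quad b_{jr}=\lambda_r^{j-1}. \tag{4}$$

The term $s=0$ in Eq. (3) is the second moment of an $N\times N$ GUE matrix $X$. The remaining terms need not form a positive covariance. Through Wick's rule they nevertheless define a linear functional $\mathbb E_Y$ on polynomials in a Hermitian matrix $Y$. For every polynomial $f$ in the matrix entries,

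$$\mathbb Ef(H)=\mathbb E_Y\mathbb E_Xf(X+Y). \tag{5}$$

***Ribbon graphs.*** A Wick pairing in $\mathbb E_Y\prod_i\operatorname{tr}Y^{j_i}$ glues polygons of perimeters $j_i$ into a ribbon graph. Consider a connected graph $\Gamma$ with $|\Gamma|$ edges and $c$ independent cycles. It contributes $N^{1-c}A(\Gamma)$. The amplitude $A(\Gamma)$ is obtained by placing $S_1$ on each edge, one tensor factor at either end, and taking the normalized trace of the cyclically ordered product at each vertex. It is real by Eq. (4).

A vertex of degree one makes the amplitude vanish. By orthonormality, a chain of $j$ edges joined at vertices of degree two acts as a single edge carrying $S_j$. Our basic estimate, for the sum over all connected graphs with a given $c\ge2$, is

$$\sum_{\Gamma}(5/4)^{2|\Gamma|}\,|A(\Gamma)|\le[Cd(d+c)]^c. \tag{6}$$

To prove it, replace all chains by single edges. The resulting skeleton has at most $3c$ edges and $2c$ vertices. By Eq. (4), the sum over the length of each chain converges, since $(5/4)^2<2$. Let $R^+_{IJ}$ be the entrywise absolute value of $R_{IJ}$ in the basis of Slater determinants. The left side of (6) is then at most $C^c$ times the sum, over skeletons, of the nonnegative amplitudes $A^+$ in which every edge carries

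$$B^+=\sum_{p=0}^r\kappa_p\sum_{|I|=|J|=p}R^+_{IJ}\otimes R^+_{JI}.$$

We read $B^+$ in two ways. Note that $R^+_{IJ}=\tilde a_I^{\,T}\tilde a_J$, where $\tilde a_I$ is the entrywise absolute value of $a_I$, and that $\sum_{|I|=p}R^+_{II}=\binom mp$.

First, the map $\Psi(Q)=\sum_p\kappa_p\sum_{I,J}R^+_{IJ}\langle R^+_{JI}Q\rangle$ is completely positive with $\Psi(1)=r+1$. Hence $\|\Psi(Q)\|\le(r+1)\|Q\|$.

Second, $B^+=\mathbb E\,Y^+\otimes Y^+$ for the genuine random matrix

$$Y^+=\sum_p\sqrt{\kappa_p}\sum_{I,J}v^{(p)}_{IJ}R^+_{IJ},$$

where the $v^{(p)}$ are independent GUE matrices of dimension $\binom lp$ with entries of unit variance. The factorization of $R^+_{IJ}$ gives $\|Y^+\|\le\sqrt d\sum_p\|v^{(p)}\|$. Therefore $\mathbb E\|Y^+\|^{2c}\le[Cd(d+c)]^c$.

Now cut the $c$ edges of a skeleton that lie outside a spanning tree, and choose a root. This gives a plane tree with at most $4c$ edges and $2c$ marked leaves. There are at most $C^c$ such trees. Fix one, and sum $A^+$ over all pairings of its marked leaves. By Wick's theorem, the sum is the expectation of the following expression: put $Y^+$ on each marked leaf, multiply in planar order at each vertex, apply $\Psi$ along each uncut edge, and take the normalized trace at the root. This expectation is at most $(r+1)^{2c}\,\mathbb E\|Y^+\|^{2c}$, which proves (6).

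Multiplied by $N^{-c}$, the bound (6) becomes $[C(\epsilon+c/n)]^c$. We retain the graphs with $c\le c_*=\lfloor c_0n\rfloor$, where $c_0$ is so small that the bracket stays below $1/2$. The sum of these bounds over $2\le c\le c_*$ is $O(\epsilon^2)$, and the sum over $3\le c\le c_*$ is $O(\epsilon^3)$.

For a sequence $\mathbf z=(z_1,z_2,\dots)$ define

$$F(\mathbf z)=\sum_{\Gamma:\,c\le c_*}\frac{N^{1-c}A(\Gamma)}{|\operatorname{Aut}\Gamma|}\prod_{\text{faces}}jz_j ,$$

where $\Gamma$ is connected and $j$ is the perimeter of the face. Assign weight $j$ to $z_j$. By the linked-cluster theorem, $e^{F}$ agrees with $\mathbb E_Y\exp\sum_jz_j\operatorname{tr}Y^j$ in all monomials of weight at most $c_*$.

Trees do not contribute to $F$. For $c=1$ only cycles contribute. The cycle of length $j$ has two faces, $2j$ automorphisms, and amplitude

$$\theta_j=\sum_{s\ge1}\lambda_s^jD^{(s)},\qquad 0\le\theta_j\le2^{-j}d^2 .$$

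Write the contribution of the graphs with one face as $N\sum_j\mu_jz_j$. Then $\mu_j=0$ for odd $j$, and $\sum_j|\mu_j|(5/4)^j/j=O(\epsilon^2)$. All other graphs have $c\ge2$ and at least two faces. Hence, if $|jz_j|\le\eta\,(5/4)^j$ with $\eta\le1$, the series converges absolutely and

$$F(\mathbf z)=N\sum_j\mu_jz_j+\frac12\sum_jj\theta_jz_j^2+O(N\epsilon^2\eta^2). \tag{7}$$

***Graphs of low order.*** The constants (2) arise as

$$N^{-2}\sum_jj\theta_j\sim\sigma^2,\qquad \sum_j\mu_j\sim\delta. \tag{8}$$

In the first sum the class $s=r$ dominates and gives $(d/N)^2M/(M-1)^2\sim\sigma^2$.

For the second sum only $c=2$ matters. There are two skeletons with one face. When their edges carry tensors $B_{p_i}$, their amplitudes are

$$\kappa_{p_1}\kappa_{p_2}\sum\langle R_1R_2R_1^\dagger R_2^\dagger\rangle
\quad\text{and}\quad
\kappa_{p_1}\kappa_{p_2}\kappa_{p_3}\sum\langle R_1R_2R_3\rangle\langle R_1^\dagger R_2^\dagger R_3^\dagger\rangle ,$$

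where $R_i=R_{I_iJ_i}$ and the sums run over $|I_i|=|J_i|=p_i$.

The second amplitude is negligible. A nonzero term of each trace is a cyclic triple of Slater determinants. Suppose the sets $I_i,J_i$ involve $u$ single-particle states in all. Let $\nu$ of these be occupied in each member of the first triple, and $\nu'$ in each member of the second. Each of the $u$ states is occupied at least once in either triple. If it is occupied only once in the first, it is created by one factor and destroyed by the next. In the second trace these actions are reversed, so it is occupied twice there. Thus $3\nu+3\nu'\ge3u$. The number of such terms is $O(l^{u+2m-\nu-\nu'})=O(N^2)$, so the amplitude is $O(d^3)$.

The first amplitude is $O(l^{2p_1+2p_2})$, so only $p_1=p_2=r$ contributes at order $d^4$. Given a Slater determinant, the leading terms move two disjoint $r$-sets of particles to two disjoint sets of empty states. There are $(1+o(1))M\binom krd^2$ such terms, each equal to $+1$. For chain lengths $i,j$, Eq. (4) therefore gives

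$$A(\Gamma)=d^4\binom krM^{-1-i-j}+o(2^{-i-j}d^4).$$

The perimeter is $2(i+j)$ and the skeleton has four automorphisms. Finally,

$$\sum_{i,j\ge1}\tfrac12(i+j)M^{-i-j}=\frac M{(M-1)^3},\qquad \frac{d^4}{N^2}\sim M^2\epsilon^2 ,$$

which proves (8).

***Contour integrals.*** Let $\beta_1,\dots,\beta_q$ be nonzero complex numbers and $t_i=\beta_i/N$. For Hermitian $Y$, the Brézin–Hikami formula [13] reads

$$\begin{aligned}\mathbb E_X\prod_i\operatorname{tr}e^{\beta_i(X+Y)}=\oint\prod_i&\left[\frac{du_i}{2\pi\mathrm i\,t_i}\,e^{\beta_iu_i}\,\frac{\det(u_i+t_i/2-Y)}{\det(u_i-t_i/2-Y)}\right]\\ &\times\prod_{i<j}\frac{(u_i-u_j)^2-(t_i-t_j)^2/4}{(u_i-u_j)^2-(t_i+t_j)^2/4}.\end{aligned} \tag{9}$$

The contours are circles about the origin which enclose the poles of the determinant ratios. Their radii differ by more than $(|t_i|+|t_j|)/2$.

This nested form follows from difference operators, in the manner of Borodin and Corwin [13]. Let $y_a$ be the eigenvalues of $Y$, and let $\Delta(y)$ be their Vandermonde determinant times $e^{N\sum y_a^2/2}$. By the Harish-Chandra–Itzykson–Zuber formula, the left side equals $\Delta^{-1}\prod_i(\sum_ae^{t_i\partial/\partial y_a})\Delta$. Writing each sum in turn as a sum of residues, on a contour inside the previous ones, gives (9).

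On large circles, the dependence on $Y$ is a factor $\exp\sum_jz_j\operatorname{tr}Y^j$ with

$$jz_j=\sum_i\big[(u_i-t_i/2)^{-j}-(u_i+t_i/2)^{-j}\big].$$

Let $\tilde Z(\beta)$ be the integral with this factor replaced by $e^{F(\mathbf z)}$. For small $t=\max|t_i|$, the contours may be deformed within $|u_i|\ge0.9$. There Eq. (7) applies with $\eta=Ct$, and $z_j=\sum_it_iu_i^{-j-1}+O(1.2^jt^3)$. Thus

$$F=\sum_{i,j}\beta_i\mu_ju_i^{-j-1}+\frac1{2N^2}\sum_jj\theta_j\Big(\sum_i\beta_iu_i^{-j-1}\Big)^2+O(N\epsilon^2t^2+d^2t^4). \tag{10}$$

We compare $\tilde Z$ with $Z(\beta)=\mathbb E\prod_i\operatorname{tr}e^{\beta_iH}$. At fixed $l$, replace $\beta$ by $\omega\beta$, let $\omega\to0$, and take radii of order $1/|\omega|$. Then $z_j=O(|C\omega|^j)$, and monomials of weight above $c_*$ contribute $O(|\omega|^{c_*+1-2q})$ to either integral. The other monomials agree after applying $\mathbb E_Y$. Equation (5), applied to each Taylor coefficient, gives

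$$\tilde Z(\omega\beta)-Z(\omega\beta)=O(|\omega|^{c_*+1-2q}). \tag{11}$$

In particular, $\tilde Z(\omega\beta)$ is analytic at $\omega=0$.

Suppose that $\sqrt n\le\beta_i\le c_1n$. On $|\omega|=2$ both functions are bounded by $\exp(C\sum\beta_i)$. For $\tilde Z$ this follows from (10) with radii $1,\dots,q$, and for $Z$ from $\|H\|\le\sqrt\chi\|W\|$. For sufficiently small $c_1=c_1(q)$, Eq. (11) and the Schwarz lemma yield

$$|\tilde Z(\beta)-Z(\beta)|\le2^{2q-c_*}e^{Cqc_1n}\to0. \tag{12}$$

***The case*** $3k\ge2m$. Here $N^{2/3}=O(n)$ and $\epsilon=O(N^{-1/3})$. The limits $\delta_c,\sigma_c$ exist, and they vanish for $3k>2m$. Take $\beta_i=\tau_iN^{2/3}$ with fixed $\tau_i\in(0,1)$ so small that (12) applies. Put $\tau=\sum_i\tau_i$ and choose the contours

$$u_j=(1+jN^{-1/3})\exp(\mathrm i\varphi_jN^{-1/3}),\qquad|\varphi_j|\le\pi N^{1/3}.$$

After multiplication by $e^{-2\sum\beta_i}$, the integrand of (9) with $Y=0$, written in the variables $\varphi_j$, is bounded by $C\exp(-\sum_j\varphi_j^2/C)$. Indeed, the pair factors are bounded, the Jacobians compensate the factors $1/t_j$, and the remaining exponent is $\sum_j\beta_j(u_j+1/u_j-2)+O(1)$.

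By (8) and (10), $F$ is uniformly bounded on these contours. For fixed $\varphi_j$ it tends to the constant $\delta_c\tau+\sigma_c^2\tau^2/2$. By dominated convergence, $e^{-2\sum\beta_i}Z(\beta)$ equals its GUE value times $\exp(\delta_c\tau+\sigma_c^2\tau^2/2)$, up to $o(1)$.

The GUE value tends to $\mathbb E\prod_i\sum_ae^{\tau_i\mathfrak a_a}$. This follows from the Airy limit of the GUE [9]. The necessary uniform integrability is supplied by the bound just given, which for the GUE holds for all $q$ and all $\tau_i\in(0,1)$. With $x_a=N^{2/3}(E_a-2)$ we obtain

$$\mathbb E\prod_{i=1}^q\sum_ae^{\tau_ix_a}\to\mathbb E\prod_{i=1}^q\sum_ae^{\tau_i(\mathfrak a_a+\delta_c+\sigma_c\xi)} .$$

These are the Laplace transforms of the $q$-th moment measures, and they converge on an open box. The exponentially weighted moment measures therefore converge weakly. Consequently, all joint moments of the counts $\#\{a:x_a>y\}$ converge.

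The number of Airy points above $y$ is a sum of independent Bernoulli variables with total mean $O(1+|y|^{3/2})$. Even after the Gaussian shift, the limiting counts thus have exponential moments, and their joint law is determined by its moments. This proves (i) and (ii).

***The case*** $3k<2m$***: tails.*** Put $L=\ln l$, and take $q=1$ and $|\beta|\le nL^4$. Then $Nt^3$ and the error in (10) tend to zero. Uniformly in $\beta$,

$$\tilde Z(\beta)=\frac N\beta\oint\frac{du}{2\pi\mathrm i}\exp\Big[\beta h(u)+\frac{\beta^2}{2N^2}\sum_jj\theta_ju^{-2j-2}+o(1)\Big],$$

where $h(u)=u+u^{-1}+\sum_j\mu_ju^{-j-1}$.

We choose a contour on which $h$ is real. The equation $\operatorname{Im}h(\rho e^{\mathrm i\varphi})/\sin\varphi=0$ is a smooth $O(\epsilon^2)$ perturbation of $\rho-1/\rho=0$. It defines a closed curve $\rho(\varphi)=1+O(\epsilon^2)$. On this curve $h=2\cos\varphi+O(\epsilon^2)$ in the $C^2$ norm. Moreover, $h$ is even in $\varphi$ and changes sign under $\varphi\to\varphi+\pi$. Its range is therefore $[-E_*,E_*]$, with

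$$E_*=h(\rho(0))=2+\sum_j\mu_j+O(\epsilon^4)=2+(1+o(1))\delta .$$

Using $\theta_j\ge0$, and the maximum principle for $|\beta|<1$, we find

$$|\tilde Z(\beta)|\le CN\exp\big[E_*|\operatorname{Re}\beta|+\tfrac12(1+o(1))\sigma^2|\beta|^2\big]. \tag{13}$$

At $\beta_0=n/L$ the quadratic term is negligible. Laplace's method gives $\tilde Z(\beta_0)\sim N\beta_0^{-3/2}e^{\beta_0E_*}/\sqrt{4\pi}$, and the prefactor diverges. By (12) and (13),

$$\mathbb Ee^{\beta_0E_1}\ge N^{-1}e^{\beta_0E_*},\qquad \mathbb Ee^{2\beta_0E_1}\le CNe^{2\beta_0E_*}.$$

The Paley–Zygmund inequality now gives

$$\mathbb P(E_1\ge E_*-C\sigma L^2)\ge1/(CN^3). \tag{14}$$

An upper bound requires $|\beta|\gg n$, where (12) is not available. We use a polynomial of low degree instead. Put $x=L^3$, $y_0=\sigma x$ and $\beta_1=x/\sigma$. Let $j$ be the largest even integer below $\beta_1\sqrt{2E_*y_0}$, and let $f(E)=T_j(E/E_*)$, where $T_j$ is the Chebyshev polynomial. Since $j=O(\sqrt n\,x^{3/2})\ll c_*$, Eq. (11) gives the exact identity

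$$\mathbb E\operatorname{tr}f(H)=\oint_{|\beta|=\beta_1}\frac{d\beta}{2\pi\mathrm i}\,\tilde Z(\beta)f_+(\beta),\qquad f_\pm(\beta)=e^{\mp\beta E_*}\sum_{i\ge0}\frac{f^{(i)}(\pm E_*)}{\beta^{i+1}} .$$

We have $|f^{(i)}(-E_*)|=f^{(i)}(E_*)\ge0$, and $f(E_*+y)\le\exp(j\sqrt{2y/E_*})$ for $y\ge0$. Hence, on the circle,

$$|e^{\pm\beta E_*}f_\pm(\beta)|\le\int_0^\infty e^{-\beta_1y}f(E_*+y)\,dy\le\int_0^\infty e^{x^2-\beta_1(\sqrt y-\sqrt{y_0})^2}dy\le e^{x^2}.$$

On the right half of the circle we use this bound for $f_+$. On the left half we substitute

$$f_+(\beta)=f_-(\beta)-\int_{-E_*}^{E_*}e^{-\beta E}f(E)\,dE .$$

The last term is entire, so its contour can be moved to the imaginary diameter, where it is bounded by $2E_*$. With (13) we obtain $\mathbb E\operatorname{tr}f(H)\le e^{(3/2+o(1))x^2}$.

On the other hand, $f\ge-1$ on the real line, $f$ increases beyond $E_*$, and $f(E_*+y_0)=e^{(2+o(1))x^2}$. Markov's inequality for $\operatorname{tr}f(H)+N$ gives

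$$\mathbb P(E_1\ge E_*+\sigma x)\le e^{-(1-o(1))x^2/2},\qquad x=L^3. \tag{15}$$

***Convexity.*** The eigenvalue $E_1$ is a convex function of Gaussian variables. By Ehrhard's inequality [14], $y\mapsto\Phi^{-1}(\mathbb P(E_1\le y))$ is concave, where $\Phi$ is the normal distribution function. Equivalently, $E_1$ has the law of $\phi(\xi)$ for a convex increasing function $\phi$.

Equations (14) and (15) give

$$\phi(L)\ge E_*-C\sigma L^2,\qquad \phi(x')\le E_*+\sigma L^3\quad\text{for some }x'\sim L^3 .$$

By convexity, $\phi'\le(1+o(1))\sigma$ on $(-\infty,L]$. Replacing $\phi(\xi)$ by $\phi(\min(\xi,L))$ changes it in $L^2$ norm by at most $[\mathbb EE_1^4\;\mathbb P(\xi>L)]^{1/4}=o(\sigma)$. The slope bound and the Gaussian Poincaré inequality then yield

$$\operatorname{Var}E_1\le(1+o(1))\sigma^2,\qquad \mathbb EE_1=E_*+O(\sigma L^3). \tag{16}$$

Since $\sigma/\delta\asymp l^{3k-2m}$, this proves the statement about the mean in (iii).

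***The Gaussian limit.*** We now exhibit asymptotically Gaussian variables that exhaust the variance bound (16). Let $\zeta_j$ be $\operatorname{tr}2T_j(W/2)$ minus its mean. The $\zeta_j$ converge jointly, with all moments, to independent centered Gaussians of variance $j$. Moreover, the trace of any fixed polynomial in $W$ differs from $n$ times its semicircle average by a variable with bounded moments [9,16]. We claim that

$$n\operatorname{Cov}(E_1,\zeta_j)\to jM^{1-j/2}. \tag{17}$$

Define $U_j(2\cos\varphi)=\sin((j+1)\varphi)/\sin\varphi$. Let $E_1(y)$ be the top eigenvalue of (1) with $W$ replaced by $W+yU_{j-1}(W)$. Gaussian integration by parts gives $\operatorname{Cov}(E_1,\Xi)=\mathbb E\,E_1'(0)$, where

$$\Xi=n\operatorname{tr}WU_{j-1}(W)-\sum_{a,b}\frac{U_{j-1}(w_a)-U_{j-1}(w_b)}{w_a-w_b}$$

has mean zero. The $w_a$ are the eigenvalues of $W$, and the diagonal terms are derivatives.

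We expand the double sum around the semicircle, as in Ref. [17]. The semicircle average of the divided difference over $w_b$ is $U_{j-2}(w_a)$, and $wU_{j-1}(w)-2U_{j-2}(w)=2T_j(w/2)$. Hence $\Xi-n\zeta_j$ is bounded in $L^2$, and by (16),

$$n\operatorname{Cov}(E_1,\zeta_j)=\mathbb E\,E_1'(0)+O(\sigma).$$

The function $E_1(y)$ is convex, $E_1(0)\to2$ in probability, and $E_1'(0)$ is bounded in $L^2$. To prove (17), it therefore suffices to show that for each small fixed $y$ of either sign,

$$E_1(y)\le2+y\,jM^{1-j/2}+Cy^2 \tag{18}$$

with probability tending to one.

Let $P=\Omega\Omega^\dagger$ and $\hat W=1\otimes W$. The matrix in question has the same nonzero spectrum as $\sqrt\chi\,\mathcal P$, where $\mathcal P=P[\hat W+yU_{j-1}(\hat W)]P$.

We use Theorem 2.1 of Ref. [6]. It concerns a Hermitian Gaussian matrix $A_0+\sum g_iA_i$ of dimension $D$ and its free model, in which free semicircular variables replace the $g_i$. Suppose that $\|\sum A_i^2\|$ is bounded and that the covariance matrix of the entries has norm $o((\ln D)^{-3})$. The theorem implies that, with probability tending to one, the spectrum lies within $o(1)$ of that of the free model. For $\hat W$ the covariance has norm $d/n$. The conclusion thus holds for every Hermitian affine expression in $P$ and $\hat W$ with fixed matrix coefficients.

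It extends to $\mathcal P$ by linearization [18]. For real $E$, the matrix $E-\mathcal P$ is the Schur complement of such an expression $\mathcal L_E$, and for bounded arguments

$$\|(E-\mathcal P)^{-1}\|\le\|\mathcal L_E^{-1}\|\le C\big(1+\|(E-\mathcal P)^{-1}\|\big).$$

Applying this on a fine finite grid of values $E$, up to an a priori bound on $\|\mathcal P\|$, excludes eigenvalues at any fixed distance above the free spectrum.

In the free model, moments are sums over noncrossing pairings. Each pair acts as the normalized partial trace over $\mathbb C^n$, which sends $P$ to the scalar $1/\chi$. Thus $P$ becomes a projection of trace $1/\chi$ that is free from a semicircular variable $w$. The trace is faithful, so these moments determine the spectrum.

Let $G_y$ be the Cauchy transform of $w+yU_{j-1}(w)$. By the theorem of Nica and Speicher [19], $\chi\mathcal P$ restricted to the range of $P$ has $\chi$ times the $R$-transform of this variable. For large $\omega$, its Cauchy transform therefore takes the value $G_y(\omega)$ at the point

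$$K_y(\omega)=\chi\omega-(\chi-1)/G_y(\omega).$$

This relation continues the transform analytically along the real axis as long as $K_y'>0$. Hence the spectrum does not extend above the value of $K_y$ at its rightmost critical point.

Write $\omega=g+1/g$ with $0<g<1$. Then $G_0=g$, and $K_0=\chi g+1/g$ has the nondegenerate minimum $2\sqrt\chi$ at $g=\chi^{-1/2}$. The semicircle average of $U_{j-1}(w)/(\omega-w)$ is $g^j$. At $y=0$ we therefore have

$$\partial_yG_y=-\frac{d\,g^j}{d\omega}=\frac{jg^{j+1}}{1-g^2}.$$

The critical value of $K_y$ is thus $2\sqrt\chi+y\,j\chi^{(3-j)/2}+O(y^2)$. Division by $\sqrt\chi$ gives (18), and hence (17).

Equations (16) and (17) imply

$$\limsup_{l\to\infty}\mathbb E\Big|n(E_1-\mathbb EE_1)-\sum_{j\le j_0}M^{1-j/2}\zeta_j\Big|^2\le\frac{M^3}{(M-1)^2}-\sum_{j\le j_0}jM^{2-j}. \tag{19}$$

The right side tends to zero as $j_0\to\infty$. This gives both the variance and the Gaussian limit in (iii), and completes the proof of the theorem.

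***Conclusions.*** The semicircle regime of EGUE($k$) contains a second transition. GUE statistics at the edge require $3k>2m$. This condition is also necessary outside the semicircle regime. Indeed, by Eq. (1), for every $k$ the trace of $W$ shifts all levels by an independent Gaussian variable of variance $\chi/n^2$. Whenever $3k<2m$, no centering can therefore make $N^{2/3}E_1$ tight.

The trace is only the first term of the non-universal fluctuation. Equation (19) identifies the rest: for $m/2<k<2m/3$, the fluctuation of the many-body ground-state energy is, to leading order, a linear statistic of the eigenvalues of the $k$-body matrix $v$.

Reference [3] proposed measuring the distance from the GUE by the ratio of independent random variables to links between Slater determinants. That ratio is of order $l^{k-m}$. Our theorem makes the proposal quantitative at the edge: universality holds precisely when the ratio is much larger than $N^{-1/3}$.

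For the unnormalized interaction $V_k$ with $2k>m$, the ground-state energy fluctuates on the scale $N^\gamma$, where

$$\gamma=\frac k{2m}-\min\Big(\frac km,\frac23\Big).$$

This exponent has its minimum at $k/m=2/3$, which accounts for the minimum near $0.7$ reported in Ref. [7].

We have not determined the limit law for $2k\le m$, or the spacings of the extreme levels in case (iii). Finite filling and the orthogonal ensemble are also not covered.
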